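\documentclass[a4paper,notitlepage]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\iw}{\mathfrak{i}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\cA}{\mathcal{A}}
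\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hch}{H^{\mathrm{ch}}}

\swapnumbers
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{nolabel}[thm]{ }
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\alph*)}}

\title{Chiral Homology and the Verlinde Formula at Admissible Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the conformal blocks of the simple affine vertex algebra $L_k(\g)$ at an arbitrary admissible level, with arbitrary highest weight insertions, on a curve of any genus carrying a very stable parabolic bundle. We prove that they are finite dimensional and satisfy the factorization rules, and we compute their dimensions in terms of the fusion rules of ordinary modules. The fusion ring is generated over its ordinary part by the homology of the affine Grassmannian, with Chern--Schwartz--MacPherson classes of Schubert cells corresponding to admissible modules. Its structure constants are given by an explicit formula in the group ring of the extended affine Weyl group. This extends the theory of Feigin and Malikov from $\mathfrak{sl}_2$ to every simple Lie algebra. The proof rests on a vanishing theorem for higher chiral homology on the projective line. For flags in special position the higher homology can survive, and its Euler characteristic is given by Verlinde's formula for the Kac--Wakimoto $S$-matrix. This gives a homological meaning to negative values of that formula.
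\end{abstract}

\section{Introduction}

\begin{nolabel}\label{no:finite}
Let $\g$ be a complex simple Lie algebra with Weyl group $W$, and let $E_\lambda$ be the irreducible module with dominant integral highest weight $\lambda$. Represent $E_\lambda$ by the alternating sum
\[ [\lambda]=\sum_{u\in W}\sgn(u)\,e^{u\cdot\lambda}. \]
The multiplicity of $E_\nu$ in $E_\mu\otimes E_\lambda$ is then the coefficient of $[\nu]$ in $\ch E_\mu\cdot[\lambda]$. Indeed this coefficient is the Euler characteristic of $H_\bullet(\n_-,E_\mu\otimes E_\lambda)_\nu$, and for dominant $\nu$ only $H_0$ is nonzero.
\end{nolabel}

\begin{nolabel}\label{no:integrable}
Let $k$ be a positive integer. The conformal blocks of the vertex algebra $L_k=L_k(\g)$ are finite dimensional, and factorization reduces their dimensions in every genus to the structure constants of a fusion ring \cite{TUY}. These constants are computed as in \ref{no:finite}, with $W$ replaced by the affine Weyl group, and the reason is again a vanishing theorem \cite{Fa,Te}. The outcome is the Verlinde formula. In the language of Beilinson and Drinfeld \cite{BD}, conformal blocks are dual to chiral homology in degree $0$. The higher chiral homology of $L_k$ vanishes \cite[Corollary 7.6.4]{Ro}.
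\end{nolabel}

\begin{nolabel}
Factorization holds for rational $C_2$-cofinite vertex algebras in general \cite{DGT}. Van Ekeren and Heluani \cite{vEH} studied chiral homology of elliptic curves beyond the $C_2$-cofinite case. They control its size by the associated scheme and its nodal limit by the Zhu algebra, and they raise the problems of passing to higher genus and of understanding the classes of positive degree.

The basic examples beyond the $C_2$-cofinite case are the quasi-lisse algebras $L_k$ at the admissible levels $k=-h^\vee+p/q$ of Kac and Wakimoto. Their irreducible highest weight modules $L(\lambda)$ are indexed by a finite set $\Adm$, and the characters are modular \cite{KW88,KW89}. However, Verlinde's formula applied to the $S$-matrix produces negative integers \cite{KoS}. For $\mathfrak{sl}_2$, Awata and Yamada \cite{AY} found different, nonnegative fusion rules. Feigin and Malikov \cite{FM} built a theory of conformal blocks on them by letting the Borel subalgebras at the marked points vary. For $\mathfrak{sl}_3$, Furlan, Ganchev and Petkova \cite{FGP98,FGP99} proposed fusion rules governed by a commutative subring of the group ring of the affine Weyl group.

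In this article we establish the analog of \ref{no:finite}--\ref{no:integrable} for every $\g$ and every admissible level.
\end{nolabel}

\begin{nolabel}
Let $G$ be the adjoint group of $\g$, and let $X$ be a smooth projective curve of genus $g$ with $n\geq1$ marked points. A \emph{parabolic bundle} $\cE$ is a $G$-bundle on $X$ with a Borel reduction at each marked point. It is \emph{very stable} if it has no nonzero nilpotent Higgs field. This is an open dense condition. We write $\Hch_0(X,\cE;\lambda_1,\dots,\lambda_n)$ for the coinvariants of $L(\lambda_1)\otimes\dots\otimes L(\lambda_n)$ twisted by $\cE$, and we put $\lambda^*=-w_0\lambda$.

\begin{thm*}[\ref{thm:finite}, \ref{thm:factorization}, \ref{cor:ring}]
Let $\lambda_1,\dots,\lambda_n\in\Adm$, and let $\cE$ be very stable and topologically trivial. Then the dimension $r_g(\lambda_1,\dots,\lambda_n)$ of $\Hch_0(X,\cE;\lambda_1,\dots,\lambda_n)$ is finite and does not depend on the pointed curve or on $\cE$. The numbers $r_0(\lambda,\mu,\nu^*)$ are the structure constants of a commutative ring $\cF_k$ with basis $\{[\lambda]\}_{\lambda\in\Adm}$, and for $g\geq1$
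\[ r_g(\lambda_1,\dots,\lambda_n)=\tr_{\cF_k}\Bigl([\lambda_1]\cdots[\lambda_n]\Bigl(\sum_{\nu\in\Adm}[\nu][\nu^*]\Bigr)^{g-1}\Bigr). \]
\end{thm*}
\end{nolabel}

\begin{nolabel}\label{no:intro-ring}
Our main result describes $\cF_k$. The extended affine Weyl group $\tW$ acts on $\cF_k$ by signed permutations. A simple reflection $s_i$ sends $[\lambda]$ to $-[\lambda]$ if $\alpha_i$ is integral for $\lambda$, and to $[s_i\cdot\lambda]$ otherwise. An element $\gamma$ of length zero sends $[\lambda]$ to $[\gamma\cdot\lambda]$.

For $\eta$ in the root lattice $Q$ of $\g$, define an operator on $\Z[\tW]$ by a sum over positive real affine roots, and take the common kernel:
\begin{equation}\label{eq:R}
D_\eta w=\sum_{\alpha>0,\ w\alpha<0}\langle\eta,\alpha^\vee\rangle\,ws_\alpha,\qquad \cR=\bigcap_{\eta\in Q}\ker D_\eta .
\end{equation}
We show that $\cR$ is a commutative subring, isomorphic to the Pontryagin ring of the affine Grassmannian. For each $y\in\tW$ it contains a unique element $\xi_y$ with the same image as $y$ in $\Z[\tW]\otimes_{\Z[W]}\sgn$. Up to sign, $\xi_y$ is the Chern--Schwartz--MacPherson class of the Schubert cell of $yW$. For instance, if $a_i^\vee$ are the comarks, then
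\begin{equation}\label{eq:xi0}
\xi_{s_0}=h^\vee-1+\sum_{i\geq0}a_i^\vee s_i .
\end{equation}

Let $\Adm_0\subset\Adm$ consist of the dominant integral weights of $\g$ in $\Adm$. These label the \emph{ordinary} modules. Every element of $\Adm$ has the form $y\cdot\mu$, with $\mu\in\Adm_0$ and $y$ in a finite set $\cA\subset\tW$ defined in \ref{no:admissible}.

\begin{thm*}[\ref{thm:fusion}]
Every $\xi\in\cR$ acts on $\cF_k$ as multiplication by $\xi[0]$. For $y,y'\in\cA$ and $\mu,\mu'\in\Adm_0$,
\[ [y\cdot\mu]\,[y'\cdot\mu']=\sum_{\mu''\in\Adm_0}N_{\mu\mu'}^{\mu''}\ \xi_y\,[y'\cdot\mu''], \]
where $N_{\mu\mu'}^{\mu''}$ are the fusion coefficients of ordinary modules.
\end{thm*}

The ordinary coefficients enter as an input. For simply laced $\g$ they are those of the integrable level $p-h^\vee$, by a theorem of Creutzig \cite{Cr}. At the boundary levels $p=h^\vee$ one has $\Adm_0=\{0\}$. In these cases every $r_g$ is therefore explicit. For example, the vacuum blocks of $L_{-3/2}(\mathfrak{sl}_3)$ have dimension $12^{g-1}+4^{g-1}+2\cdot3^{g-1}$.
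\end{nolabel}

\begin{nolabel}
Higher chiral homology connects these fusion rules with the negative ones. Fix $\lambda,\nu\in\Adm$ and $y\in\cA$. On the trivial bundle over $\bP^1$ take the flags $B_+$, $\psi B_+\psi^{-1}$ and $B_-$ at $0,1,\infty$, where $\psi\in G$. In \ref{no:complex} we define chiral homology groups $\Hch_j(\psi)$ of the universal affine vertex algebra. Their coefficients are $L(\lambda)$ and natural covers of $L(y\cdot0)$ and $L(\nu^*)$. In degree $0$ one recovers the coinvariants of the three irreducible modules.

\begin{thm*}[\ref{thm:vanishing}, \ref{thm:verlinde}]
The groups $\Hch_j(\psi)$ are finite dimensional and vanish for $j>\dim G/B_+$. If the flags are very stable, they vanish for all $j>0$. If the flags at $1$ and $\infty$ coincide and $q$ is prime to the lacing number of $\g$, then
\[ \sum_j(-1)^j\dim\Hch_j(\psi)=\sum_{\sigma\in\Adm}\frac{S_{(y\cdot0)^*,\sigma}\,S_{\nu,\sigma}\,(S^{-1})_{\sigma,\lambda}}{S_{0,\sigma}}, \]
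where $S$ is the Kac--Wakimoto $S$-matrix.
\end{thm*}

Thus a negative value of the right hand side forces chiral homology in odd degree. For $\mathfrak{sl}_2$ it forces a nonzero first chiral homology group.
\end{nolabel}

\begin{nolabel}
We mention some related work. Conformal blocks of quasi-lisse algebras on elliptic curves with line bundles are studied by Arakawa, van Ekeren and Li \cite{AvEL}, and the case $r_1(0)=|\Adm|$ of our formula should be compared with their results. The tensor category of ordinary modules was constructed in \cite{CHY}. Creutzig and Ridout \cite{CR} gave a different explanation of the negative coefficients for $\mathfrak{sl}_2$, using relaxed and spectrally flowed modules. The first chiral homology of $\bP^1$ is related to extensions of modules in \cite{CvEGH}.

We use Arakawa's theorems on $L_k$ \cite{A15,A16} and the description of its Zhu algebra in \cite{AvE}. The proof of factorization follows the sewing method of \cite{TUY}, applied at an orbifold node as in the theory of twisted conformal blocks \cite{HK}. Twisting functors are due to Arkhipov \cite{Ark}; see \cite{A14} for their use at admissible level. The ring $\cR$ is a group ring version of Peterson's subalgebra of the nil-Hecke ring, in the form given by Lam \cite{Lam}. The operators we use to study it were introduced for finite flag varieties in \cite{AM,AMSS}.
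\end{nolabel}

\begin{nolabel}[Geometric considerations]
The following picture explains why Schubert cells appear. Inserting $L(y\cdot0)$ at a point amounts to integrating over all Hecke modifications of type $y$ at that point. These form an affine space, so the chiral homology becomes the de Rham cohomology of a Schubert cell. Its coefficients are a regular holonomic $\mathcal D$-module whose local Euler characteristics are given by the Kac--Wakimoto character formula. For general flags the cell is transversal to the singularities, only one cohomology group survives, and its dimension is an intersection number of characteristic classes. When two flags coincide a torus acts, and the Euler characteristic comes from a single fixed point.
\end{nolabel}

\begin{nolabel}
Section \ref{sec:prelim} fixes notation and quotes the results on $L_k$ that we need. Section \ref{sec:homology} studies $\cR$. Sections \ref{sec:blocks} and \ref{sec:nodal} prove finite dimensionality and factorization. Section \ref{sec:twisting} treats twisting functors, and Section \ref{sec:line} contains the vanishing theorem. The fusion rules are deduced in Section \ref{sec:fusion}. We give examples in Section \ref{sec:examples} and list open problems in Section \ref{sec:conclusion}.
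\end{nolabel}

\section{Preliminaries on Affine Vertex Algebras}\label{sec:prelim}

In this section we set up notation for affine Lie algebras, recall the representation theory of $L_k$, and define the $\tW$-module $\cF_k$.

\begin{nolabel}
Fix $\g=\n_-\oplus\h\oplus\n_+$, with Borel subgroups $B_\pm\subset G$, Borel subalgebras $\fb_\pm$ and maximal torus $T$. We write $Q\subset P$ for the root and weight lattices, $Q^\vee\subset P^\vee$ for the coroot and coweight lattices, and $h$, $h^\vee$, $r^\vee$ for the Coxeter, dual Coxeter and lacing numbers. The normalized invariant form identifies $\h$ with $\h^*$.

Let $\hg=\g((t))\oplus\C K$, with real roots $\Delta\supset\Delta_+$ and Chevalley generators $e_i,\alpha_i^\vee,f_i$ for $i\geq0$. These integrate to homomorphisms $\varphi_i:\SL_2\to G[t^{\pm1}]$. The Iwahori subgroup $I\subset G[[t]]$ has Lie algebra $\iw=\h\oplus\hn_+$, and $\hn_-=\n_-\oplus t^{-1}\g[t^{-1}]$.

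Put $\hW=W\ltimes Q^\vee$ and $\tW=W\ltimes P^\vee=Z\ltimes\hW$, where $Z$ is the group of elements of length zero. We set $\sgn(w)=(-1)^{\ell(w)}$ and choose representatives $\dot w\in G[t^{\pm1}]$, with $\dot s_i\in\varphi_i(\SL_2)$.
\end{nolabel}

\begin{nolabel}\label{no:modules}
Unless stated otherwise, $\hg$-modules are smooth of level $k$. They are thus modules over the universal affine vertex algebra $V^k$. A weight $\lambda\in\h^*$ is extended to $\widehat\lambda=\lambda+k\Lambda_0$, and the dot action of $\tW$ on affine weights modulo $\delta$ is viewed as an action on $\h^*$. In particular $t_\beta\cdot\lambda=\lambda+\kappa\beta$, where $\kappa=k+h^\vee$.

For $\psi\in G((t))$, let ${}^\psi M$ be the space $M$ with $a\in\hg$ acting as $\Ad(\psi^{-1})a$. Likewise a map $\psi:S\to G((t))$ from an affine variety gives a module ${}^\psi(M\otimes\C[S])$. The maximal ideal of $V^k$ is stable under $G[[t]]$, so by gauge covariance of vertex operators \cite[Chapter 7]{FBZ} a twist of an $L_k$-module is an $L_k$-module.

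Let $\cO_k$ be the category of modules on which $\h$ acts semisimply and $\hn_+$ acts locally nilpotently. On such a module $I$ acts compatibly with its action on $\hg$, so that ${}^{\psi b}M\cong{}^\psi M$ for $b\in I$. On a highest weight module, the differential of this action differs from the given action of $\iw$ by the highest weight.
\end{nolabel}

\begin{nolabel}\label{no:admissible}
From now on $k$ is \emph{admissible}. This means that $\kappa=p/q$ with $p,q$ coprime positive integers, where $p\geq h^\vee$ if $q$ is prime to $r^\vee$ and $p\geq h$ otherwise. Let
\[ \Delta(\lambda)=\{\alpha\in\Delta:\langle\widehat\lambda+\widehat\rho,\alpha^\vee\rangle\in\Z\}, \]
and let $W(\lambda)$ be the group generated by the corresponding reflections. We define $\Adm$ as the set of $\lambda$ such that $\Delta(\lambda)$ is $\tW$-conjugate to $\Delta(0)$ and $\langle\widehat\lambda+\widehat\rho,\alpha^\vee\rangle>0$ for all $\alpha\in\Delta(\lambda)\cap\Delta_+$. It is finite and stable under $\lambda\mapsto\lambda^*$. Put
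\[ \Adm_0=\Adm\cap P,\qquad \cA=\{y\in\tW: y(\Delta(0)\cap\Delta_+)\subset\Delta_+\}. \]
Then $\Adm=\cA\cdot\Adm_0$ \cite{KW89,A16}.
\end{nolabel}

\begin{thm}\label{thm:known}
Let $k$ be admissible.
\begin{enumerate}
\item \cite{KW88} For $\lambda\in\Adm$, the character of $L(\lambda)$ is $\sum_{u\in W(\lambda)}\sgn(u)\ch M(u\cdot\widehat\lambda)$, where $M(-)$ denotes a Verma module.
\item \cite{A16} The nonzero highest weight $\hg$-modules which are $L_k$-modules are the $L(\lambda)$ with $\lambda\in\Adm$.
\item \cite{AvE} The Zhu algebra of $L_k$ is a finite product of quotients of $U(\g)$ by annihilators of irreducible $\g$-modules with highest weights in $\Adm$.
\item \cite{A15} The associated variety of $L_k$ is contained in the nilpotent cone.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:singular}
In any $L_k$-module, $\h$ acts semisimply on the space of vectors killed by $\hn_+$. A nonzero such vector of weight $\lambda$ generates a copy of $L(\lambda)$, and $\lambda\in\Adm$.
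\end{lem}

\begin{proof}
The vectors killed by $t\g[[t]]$ form a module over the Zhu algebra. By \ref{thm:known} c), the center of $U(\g)$ acts on them through a finite reduced quotient, supported at regular central characters. On $\n_+$-invariants it acts through the Harish-Chandra homomorphism. The map $\h^*\to\h^*/W$ is \'etale over regular points, so $\Sym\h$ also acts through a finite reduced quotient. Now apply \ref{thm:known} b).
\end{proof}

\begin{nolabel}\label{no:F}
For $\lambda\in\Adm$ consider the formal sum
\[ [\lambda]=\sum_{u\in W(\lambda)}\sgn(u)\,e^{u\cdot\lambda}. \]
These sums have disjoint supports. Let $\cF_k$ be their $\Z$-span, with the bilinear form $\langle\ ,\ \rangle$ for which they are orthonormal. The group $\tW$ acts on $\cF_k$ by $e^\mu\mapsto e^{w\cdot\mu}$, and this is the action described in \ref{no:intro-ring}. The number $\langle w[\nu],[\lambda]\rangle$ is the coefficient of $e^{w\cdot\nu}$ in $[\lambda]$. We have $u[0]=\sgn(u)[0]$ for $u\in W$, and $y[\mu]=[y\cdot\mu]$ for $y\in\cA$ and $\mu\in\Adm_0$.
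\end{nolabel}

\section{Homology of the Affine Flag Variety}\label{sec:homology}

In this section we identify the ring $\cR$ of \eqref{eq:R}, and show that suitable Euler characteristics define elements of it.

\begin{nolabel}
Let $I_-\subset G[t^{-1}]$ be the preimage of $B_-$ under evaluation at $\infty$. Kashiwara's thick flag variety $\bX=G((t))/I_-$ classifies $G$-bundles on $\bP^1$ with a trivialization on the formal disc at $0$ and a flag at $\infty$. Its $I$-orbits $\bX^w=I\dot wI_-/I_-$ have codimension $\ell(w)$. The quotient $\cB_2=I\backslash\bX$ is the stack of bundles with flags at $0$ and $\infty$. We say that its point corresponding to $\bX^w$ has \emph{type} $w$.

The thin flag variety $\Fl=G[t^{\pm1}]/I_-\subset\bX$ is the union of the cells $X_w=I_-\dot wI_-/I_-\cong\bA^{\ell(w)}$. It projects to $\Gr=G[t^{\pm1}]/G[t^{-1}]$, and for each $i$ it is a $\bP^1$-bundle $\pi_i$ over a partial flag variety. For $\eta\in Q$, the flag at $\infty$ defines a line bundle $\cL_\eta$ on $\bX$, of degree $\langle\eta,\alpha_i^\vee\rangle$ on the fibers of $\pi_i$.

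Let $c_*$ be MacPherson's transformation from constructible functions to homology \cite{Mac}, and put $\mathsf c_w=c_*(1_{X_w})$. This class is $[\overline{X_w}]$ plus terms of lower dimension. Hence $w\mapsto\mathsf c_w$ identifies $\Z[\tW]$ with $H_\bullet(\Fl,\Z)$.
\end{nolabel}

\begin{prop}\label{prop:R}
Under this identification $D_\eta$ is the cap product with $c_1(\cL_\eta)$. The subgroup $\cR\subset\Z[\tW]$ is a commutative subring isomorphic to $H_\bullet(\Gr,\Z)$, and it maps bijectively onto $\Z[\tW]\otimes_{\Z[W]}\sgn$.
\end{prop}

\begin{proof}
On constructible functions we have $\pi_i^*\pi_{i*}1_{X_w}=1_{X_w}+1_{X_{ws_i}}$. By the Verdier--Riemann--Roch formula for smooth maps \cite{Yo}, the operator
\[ \mathsf T_i=c(T_{\pi_i})\cap\pi_i^*\pi_{i*}-1 \]
therefore sends $\mathsf c_w$ to $\mathsf c_{ws_i}$. Right translation by $\gamma\in Z$ sends $\mathsf c_w$ to $\mathsf c_{w\gamma}$.

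Write $x_\eta$ for the cap product with $c_1(\cL_\eta)$. We have $T_{\pi_i}=\cL_{\alpha_i}$, where $\alpha_i$ is taken modulo $\delta$, and the usual relation $\pi_i^*\pi_{i*}x_\eta=x_{s_i\eta}\pi_i^*\pi_{i*}+\langle\eta,\alpha_i^\vee\rangle$ for a $\bP^1$-bundle. Together they give
\[ x_\eta\mathsf T_i=\mathsf T_ix_{s_i\eta}+\langle\eta,\alpha_i^\vee\rangle . \]
Induction on length now shows that $x_\eta=D_\eta$.

Let $G_c$ be the compact form of $G$, and let $\Omega G_c$ be its group of based polynomial loops. The action map $\Omega G_c\times G/B_-\to\Fl$ is a homeomorphism, and it induces $\Omega G_c\cong\Gr$ \cite[Chapter 8]{PS}. The bundles $\cL_\eta$ are pulled back from $G/B_-$, and their Chern classes generate its rational cohomology. So the common kernel of the $x_\eta$ is the image of $H_\bullet(\Omega G_c)$ under $a\mapsto a*\mathsf c_1$.

The left action of $\Omega G_c$ preserves each fibration $\pi_i$ and commutes with right translations. Hence $H_\bullet(\Omega G_c)$ commutes with the $\mathsf T_i$ and with $Z$. If $a*\mathsf c_1=\sum a_w\mathsf c_w$, it follows that $a*\mathsf c_v=\sum a_w\mathsf c_{wv}$. Thus $a\mapsto\sum a_ww$ is an isomorphism from the commutative ring $H_\bullet(\Omega G_c)$ onto $\cR$.

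The projection to $\Gr$ sends $\mathsf c_w$ to the class of the cell of $wW$, because its fibers on $X_w$ are affine spaces. So $\cR$ maps bijectively onto $\Z[\tW/W]$. Finally the automorphism $w\mapsto\sgn(w)w$ anticommutes with every $D_\eta$ and so preserves $\cR$. This gives the last assertion.
\end{proof}

\begin{lem}\label{lem:transversal}
Let $Y$ be a smooth projective variety and $Y^\circ\subset Y$ the complement of a simple normal crossing divisor. Let $\phi:Y\to\bX$ be a morphism whose restriction to $Y$, and to every intersection of boundary components, is transversal to all the $\bX^w$. If the bundles $\phi^*\cL_\eta$ are trivial, then
\[ \sum_w\sgn(w)\,\chi\bigl(Y^\circ\cap\phi^{-1}\bX^w\bigr)\,w\in\cR . \]
\end{lem}

\begin{proof}
Choose $m$ so that $\phi$ lands in the open set $\bigcup_{\ell(w)\leq m}\bX^w$. A sufficiently small congruence subgroup of $I$ acts freely on this set, with quotient a smooth variety $U$ \cite{KT,KS}. The orbits $U^w$ form a Whitney stratification of $U$ by affine spaces. The classes $\mathsf s_w=c(TU)^{-1}c_*(1_{U^w})$ have leading terms $[\overline{U^w}]$, so they form a basis of $H^\bullet(U)$.

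We use two theorems of Sch\"urmann \cite{Sch}. On smooth varieties, the class $c(T)^{-1}c_*(f)$ commutes with pullback along maps transversal to a Whitney stratification adapted to $f$. It is also multiplicative on functions adapted to transversal Whitney stratifications. They give
\begin{equation}\label{eq:schurmann}
\chi\bigl(Y^\circ\cap\phi^{-1}\bX^w\bigr)=\bigl\langle\mathsf s_w,\ \phi_*c_*(1_{Y^\circ})\bigr\rangle .
\end{equation}

This formula uses only the transversality hypothesis. It applies in particular to the Bott--Samelson compactification of $X_v$, for $\ell(v)\leq m$. Indeed its closed strata are obtained from an open point of $\cB_2$ by iterated $\bP^1$-correspondences, so they are smooth over $\cB_2$. Counting $T$-fixed points, we find $\langle\mathsf s_w,\mathsf c_v\rangle=\chi(X_v\cap\bX^w)=\delta_{vw}$.

So the $\mathsf c_v$ form the dual basis of $H_\bullet(U)$, and \eqref{eq:schurmann} says that $\phi_*c_*(1_{Y^\circ})=\sum_w\chi(Y^\circ\cap\phi^{-1}\bX^w)\mathsf c_w$. By the projection formula this class is killed by each $c_1(\cL_\eta)$. We conclude by Proposition \ref{prop:R}, since $w\mapsto\sgn(w)w$ preserves $\cR$.
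\end{proof}

\section{Conformal Blocks}\label{sec:blocks}

In this section we define chiral homology twisted by a parabolic bundle and prove that, in degree $0$, it is finite dimensional for very stable bundles.

\begin{nolabel}\label{no:def}
Let $X$ be a smooth projective curve with marked points $x_1,\dots,x_n$ and local coordinates at them. We assume that the complement $X^\circ$ of the marked points is affine. Let $\cE$ be a parabolic bundle with underlying $G$-bundle $E$, trivialized on the formal discs so that each flag is $B_+$. The Lie algebra $\fa=\Gamma(X^\circ,\g_E)$ lifts uniquely to the central extension of $\g((t))^{\oplus n}$. For modules $M_1,\dots,M_n$ we put
\[ \Hch_j(X,\cE;M_1,\dots,M_n)=H_j(\fa,M_1\otimes\dots\otimes M_n). \]
This is the chiral homology of $V^k$ with these insertions \cite[\S4.8]{BD}. For $L_k$-modules and $j=0$ it is also the space of coinvariants of $L_k$ \cite[Chapter 9]{FBZ}. We abbreviate $L(\lambda_i)$ to $\lambda_i$.

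The bundle $E$ is trivial on $X^\circ$, and the same holds \'etale locally in families \cite{DS}. So we may instead take $\fa=\g\otimes\C[X^\circ]$ and replace $M_i$ by ${}^{\psi_i}M_i$, for suitable $\psi_i\in G((t))$.

We will often use Shapiro's lemma in the following form. Suppose the insertion at some of the points is induced from a module $N$ over an open subalgebra $\mathfrak k$, and that each component of $X$ has a further marked point. Then $\fa+\mathfrak k$ is the whole loop algebra at these points. Consequently the homology equals that of $\fa\cap\mathfrak k$, with the induced module replaced by $N$.
\end{nolabel}

\begin{lem}\label{lem:null}
Let $M$ be a smooth module over $n$ commuting copies of $\hg$, one for each marked point. Suppose that on each component of $X$ there is a point at which $M$ is an $L_k$-module. Let $\overline M$ be the largest quotient of $M$ which is an $L_k$-module at every point. Then $M$ and $\overline M$ have the same $\g\otimes\C[X^\circ]$-coinvariants.
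\end{lem}

\begin{proof}
Let $f$ be an invariant functional on $M$ and let $v\in M$. The series $f(Y_i(a,t)v)$, for $a\in V^k$, are the expansions at the points $x_i$ of one regular section over $X^\circ$ of the dual of the vertex algebra bundle \cite[Chapters 9, 10]{FBZ}. Restrict this section to the subbundle given by the maximal ideal of $V^k$. It vanishes near one point of each component, hence everywhere. So $f$ factors through $\overline M$.
\end{proof}

\begin{nolabel}
Let $\g_\cE\subset\g_E$ be the sheaf of sections whose value at each $x_i$ lies in the given Borel subalgebra. The dual of $H^1(X,\g_\cE)$ is the space of \emph{Higgs fields}. These are the sections of $\g_E\otimes\omega_X(\sum x_i)$ with residues in the nilradicals of the given Borel subalgebras. Very stability is an open condition, since the nilpotent Higgs fields form a closed cone. The next proof is Ginzburg's argument \cite{Gi}, adapted to flags.
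\end{nolabel}

\begin{lem}\label{lem:dense}
Very stable bundles are dense in the stack of parabolic bundles on any pointed curve.
\end{lem}

\begin{proof}
Otherwise there is a variety $S$, smooth over the stack, carrying a family $\Phi$ of nonzero nilpotent Higgs fields. Over the geometric generic point of $S$, the bundle is trivial at the generic point of $X$. There the Jacobson--Morozov theorem gives a Borel subalgebra whose nilradical contains $\Phi$, and this extends to a Borel reduction on all of $X$.

After replacing $S$ by a variety \'etale over it, we have such a reduction $F$ on $X\times S$, in constant relative position to the flag at each $x_i$. The Kodaira--Spencer map then factors through $H^1(X,\fb_F\cap\g_\cE)$, which is annihilated by $\Phi$. But it is onto $H^1(X,\g_\cE)$, so $\Phi=0$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:coherent}
Let $R$ be a Noetherian $\C$-algebra, $\psi_i\in G(R((t)))$ and $\lambda_i\in\Adm$. Let $M=\bigotimes_R{}^{\psi_i}(L(\lambda_i)\otimes R)$. Let $\fa$ be a Lie $R$-subalgebra of $\g\otimes R((t))^{\oplus n}$, lifted to the central extension, such that
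\[ N=\g\otimes R((t))^{\oplus n}\Big/\Bigl(\fa+\bigoplus\Ad(\psi_i)\iw_R\Bigr) \]
is finitely generated. View the dual of a fiber of $N$ as a space of tuples of $\g$-valued formal one-forms. Suppose that at some $\C$-point this space contains no nonzero tuple of nilpotent forms. Then, in a neighborhood of that point, the same is true and $M/\fa M$ is finitely generated.
\end{lem}

\begin{proof}
Let $F$ be an invariant homogeneous polynomial of positive degree. By \ref{thm:known} d), the maximal ideal of $V^k$ contains a homogeneous vector $a$ whose image in the $C_2$-algebra $\Sym\g$ is a power $F^m$. The remaining monomials of $a$ have smaller PBW degree.

Apply the modes of $a$ to the highest weight vector of $L(\lambda_i)$. This shows that, for the PBW filtration, $\gr L(\lambda_i)$ is a quotient of $\Sym(\g((t))/\iw)$ in which the Laurent coefficients of $\Phi\mapsto F(\Phi)^m$ vanish. Here $\Phi\in\iw^\perp$.

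Hence $\gr(M/\fa M)$ is a quotient of $A=\Sym_RN/J$, where $J$ is generated by these coefficients for all $i$ and all $F$. By hypothesis the fiber of $A$ at the given point is supported at the origin, so it vanishes in some degree $d$. By Nakayama's lemma $A_d=0$ in a neighborhood. Since $A$ is generated in degree one, it vanishes there in all higher degrees. Both assertions follow.
\end{proof}

\begin{thm}\label{thm:finite}
Let $\lambda_1,\dots,\lambda_n\in\Adm$. For $X$ connected of genus $g$ and $\cE$ very stable and topologically trivial, the number
\[ r_g(\lambda_1,\dots,\lambda_n)=\dim\Hch_0(X,\cE;\lambda_1,\dots,\lambda_n) \]
is finite and independent of the pointed curve and of $\cE$.
\end{thm}

\begin{proof}
The stack of pointed curves with a topologically trivial parabolic bundle is smooth and irreducible. Its very stable locus is open, and nonempty by Lemma \ref{lem:dense}. On smooth charts of this locus the coinvariants form a coherent sheaf, by Lemma \ref{lem:coherent}. Since $k\neq-h^\vee$, the actions of $\hg$ and of the Sugawara operators make this sheaf a twisted $\mathcal D$-module \cite[Chapters 17, 18]{FBZ}. It is therefore locally free.
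\end{proof}

\section{The Nodal Limit}\label{sec:nodal}

In this section we prove the factorization rules. We let the bundle degenerate together with the curve, so that only the Cartan subalgebra survives at the node. The role of the Zhu algebra is then played by the semisimple quotient of $\Sym\h$ found in Lemma \ref{lem:singular}.

\begin{nolabel}\label{no:sewing}
Put $L(\nu)'={}^{\dot w_0}L(\nu^*)$. It has a nondegenerate pairing with $L(\nu)$ for which $at^n$ is adjoint to $-at^{-n}$. The principal grading $L(\nu)=\bigoplus_{d\geq0}L(\nu)_d$ has finite dimensional pieces, so we may form
\[ \Gamma_\nu=\sum_{d\geq0}s^d\,\mathrm{id}_{L(\nu)_d}\in\bigl(L(\nu)\otimes L(\nu)'\bigr)[[s]]. \]
If $a\in\g$ has height $m$, then $at^n$ lowers the principal degree by $m+hn$. Therefore
\begin{equation}\label{eq:sewing}
\bigl(s^j\,at^n\otimes1+s^i\,1\otimes at^{-n}\bigr)\Gamma_\nu=0\qquad\text{whenever } i-j=m+hn .
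\end{equation}
\end{nolabel}

\begin{thm}\label{thm:factorization}
Let $\vec\lambda$ and $\vec\mu$ be nonempty tuples in $\Adm$. Then $r_g(\vec\lambda,0)=r_g(\vec\lambda)=r_g(\vec\lambda^*)$ and $r_0(\lambda,\nu^*)=\delta_{\lambda\nu}$. Moreover
\[ r_{g+1}(\vec\lambda)=\sum_{\nu\in\Adm}r_g(\vec\lambda,\nu,\nu^*),\qquad r_{g+g'}(\vec\lambda,\vec\mu)=\sum_{\nu\in\Adm}r_g(\vec\lambda,\nu)\,r_{g'}(\vec\mu,\nu^*). \]
\end{thm}

\begin{proof}
An insertion of $L(0)$ may be replaced by $V^k$, by Lemma \ref{lem:null}, and then removed by Shapiro's lemma. The diagram automorphism $-w_0$ gives the invariance under $*$. The trivial bundle on $\bP^1$ with opposite flags at $0$ and $\infty$ is very stable, and its coinvariants are dual to the invariant pairings of $L(\lambda)$ with $L(\nu)'$. This proves the first assertions.

We treat both factorization rules at once. Let $X$ be a curve with one or two components, marked points $x_1,\dots,x_n$ and two further points $x',x''$. Choose a very stable, topologically trivial bundle on each component, with flags at all these points. Trivialize it on $X^\circ=X\setminus\{x_1,\dots,x_n\}$. Since $G$ is generated by root subgroups, we can arrange that the flags at $x'$ and $x''$ are $B_+$ and $B_-$. Let $M=\bigotimes{}^{\psi_i}L(\lambda_i)$ be the insertion at the $x_i$.

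\emph{The family.} Choose holomorphic coordinates $z',z''$ at $x',x''$. Let $\mathcal X$ be the family of curves over a small closed disc obtained by the plumbing $z'z''=s^h$. Near the node it is the quotient of the $(u,v)$-plane by the $h$-th roots of unity, with $z'=u^h$, $z''=v^h$ and $s=uv$.

Define a sheaf of Lie algebras $\cG$ on $\mathcal X$ as follows. Away from the neck it is $\g\otimes\cO$. Near the node it is the sheaf of invariants generated by the elements $a\,u^iv^j$, where $a$ has height $m$ and $i-j=m+hn$ for some $n\in\Z$. Such an element is identified with
\begin{equation}\label{eq:gluing}
s^j\,a\,(z')^{n}\ \text{ near }x',\qquad s^i\,a\,(z'')^{-n}\ \text{ near }x''.
\end{equation}
The sheaf $\cG$ is coherent and flat over the disc. For $s\neq0$ it is the adjoint bundle of the flat bundle obtained by gluing with $s^{\rho^\vee}\in T$. Together with the $\psi_i$ this defines a topologically trivial parabolic bundle $\cE_s$ on the smooth curve $\mathcal X_s$.

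Let $R$ be the ring of functions holomorphic near the closed disc. Let $\fa$ be the $R$-algebra of sections of $\cG$ with poles along the $x_i$. Its formation commutes with restriction to fibers, since $\sum x_i$ is relatively ample. By the residue theorem it lifts to the central extension with zero central component. Its fiber at $s=0$ is
\[ \fa_0=\{a\in\g\otimes\C[X^\circ]:\ a(x')\in\fb_+,\ a(x'')\in\fb_-,\text{ with equal components in }\h\}. \]

\emph{Coherence.} We apply Lemma \ref{lem:coherent} at $s=0$. The module $N$ is finitely generated because $\mathcal X$ is proper over the disc. By Serre duality, an element of the dual of its fiber is a Higgs field on $X$, except that its residues at $x'$ and $x''$ are only known to lie in $\fb_+$ and $\fb_-$. If it is nilpotent near the $x_i$, then it is nilpotent everywhere. These two residues then lie in $\n_+$ and $\n_-$, so the field is zero by very stability. After shrinking the disc, we conclude that $H=(M\otimes R)/\fa(M\otimes R)$ is finitely generated and that $\cE_s$ is very stable for $s\neq0$.

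\emph{The special fiber.} By Shapiro's lemma, $H/sH$ is the space of coinvariants on $X$ with one more insertion $\bM$ at the pair $x',x''$. Here $\bM$ is induced from the two Iwahori subalgebras acting on $\Sym\h$, where $a\in\h$ acts by multiplication by $a$ at $x'$ and by $-a$ at $x''$. By Lemma \ref{lem:singular}, the largest quotient of $\bM$ which is an $L_k$-module at both points is $\bigoplus_{\nu\in\Adm}L(\nu)\otimes L(\nu)'$. Lemma \ref{lem:null} now gives
\begin{equation}\label{eq:special}
H/sH\cong\bigoplus_{\nu\in\Adm}\Hch_0\bigl(X,\cE;\lambda_1,\dots,\lambda_n,\nu,\nu^*\bigr).
\end{equation}

\emph{Flatness.} Let $f$ be a functional on the summand $\nu$ of \eqref{eq:special}. Define an $R$-linear map $M\otimes R\to\C[[s]]$ by $m\mapsto f(m\otimes\Gamma_\nu)$. Expand $a\in\fa$ in powers of $s$. Its coefficients are rational functions on $X$, whose Laurent expansions at $x'$ and $x''$ are given by \eqref{eq:gluing}. The invariance of $f$ and \eqref{eq:sewing} imply that $f(am\otimes\Gamma_\nu)=0$.

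So every functional on $H/sH$ lifts to a map $H\to\C[[s]]$. It follows that $H$ is free near $s=0$. Comparing \eqref{eq:special} with a nearby fiber proves the theorem.
\end{proof}

The next statement is a formal consequence of Theorem \ref{thm:factorization}; see \cite[\S\S5, 6]{Be}.

\begin{cor}\label{cor:ring}
The product $[\lambda][\mu]=\sum_\nu r_0(\lambda,\mu,\nu^*)[\nu]$ makes $\cF_k$ a commutative associative ring with unit $[0]$. Multiplication by $[\lambda^*]$ is adjoint to multiplication by $[\lambda]$. If $\mathsf h=\sum_\nu[\nu][\nu^*]$, then
\[ r_g(\lambda_1,\dots,\lambda_n)=\bigl\langle\mathsf h^g[\lambda_1]\cdots[\lambda_n],[0]\bigr\rangle, \]
and for $g\geq1$ this is the trace of $\mathsf h^{g-1}[\lambda_1]\cdots[\lambda_n]$ on $\cF_k$.
\end{cor}

\section{Twisting Functors}\label{sec:twisting}

In this section we present twisting functors as de Rham cohomology over an affine line. We use them to bound the homology of twisted modules with respect to $\hn_-$.

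\begin{nolabel}\label{no:T}
Fix $i$, and let $\fl=\h+\C K+\C e_i+\C f_i$. Let $\fu_\pm\subset\hn_\pm$ be the ideals of codimension one normalized by $\fl$. Call an $\fl$-module \emph{nonintegral} if $\h$ acts semisimply, $e_i$ acts locally nilpotently, and $\alpha_i^\vee$ has no integer eigenvalue. Such a module is a direct sum of irreducible Verma modules. In particular $f_i$ acts injectively on it.

Put $\psi_i(x)=\dot s_i\exp(xf_i)$ for $x\in\bA^1$. This parametrizes the cell $I\dot s_iI/I$. For a module $M$, write $M[x]={}^{\psi_i}(M\otimes\C[x])$. The operator $\nabla=\partial_x+f_i$ commutes with the twisted action, and we define
\[ T_iM=M[x]/\nabla M[x]. \]
If $f_i$ is injective on $M$, then $\nabla$ is injective. The same definition makes sense for modules over $\fl$, and for not necessarily smooth modules over $\g[t^{\pm1}]\oplus\C K$.
\end{nolabel}

\begin{lem}\label{lem:T}
The functor $T_i$ preserves $\cO_k$. It sends the nonintegral Verma $\fl$-module of highest weight $\lambda$ to the one of highest weight $s_i\cdot\lambda$. If $\alpha_i\notin\Delta(\lambda)$, it sends highest weight $\hg$-modules of weight $\lambda$ to highest weight modules of weight $s_i\cdot\lambda$, and $T_iL(\lambda)\cong L(s_i\cdot\lambda)$.
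\end{lem}

\begin{proof}
On $M[x]$ the element $e_i$ acts as $\pm f_i$, and $a\in\h$ acts as $s_i(a)+\alpha_i(a)xf_i$. Modulo the image of $\nabla$, the operator $f_i$ equals $-\partial_x$. Thus $e_i$ acts on $T_iM$ as $\mp\partial_x$. If $v$ has weight $\lambda$, the class of $x^nv$ has weight $s_i\cdot\lambda-n\alpha_i$. Since $\psi_i(x)$ normalizes $\fu_+$, the first assertion follows.

If $M$ is a Verma $\fl$-module generated by $v$, then the classes of the $x^nv$ form a basis of $T_iM$. This gives the second assertion.

Now let $M$ be a highest weight $\hg$-module, so that $M=U(\fu_-)M_0$ for a Verma $\fl$-module $M_0$ killed by $\fu_+$. Since $\psi_i(x)$ normalizes $\fu_\pm$, we get $T_iM=U(\fu_-)T_iM_0$ and $\fu_+T_iM_0=0$. So $T_iM$ has highest weight $s_i\cdot\lambda$.

On nonintegral modules $T_i$ is exact and faithful, and $T_i^2$ preserves graded characters. Hence the highest weight module $T_i^2L(\lambda)$ is irreducible, and therefore so is $T_iL(\lambda)$.
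\end{proof}

\begin{nolabel}\label{no:Vy}
Let $y=\gamma s_{i_1}\cdots s_{i_l}$ be a reduced expression of an element of $\cA$, with $\gamma\in Z$. Put
\[ M_j=T_{i_{j+1}}\cdots T_{i_l}V^k,\qquad V_y={}^{\dot\gamma}M_0 . \]
No inversion of $y$ lies in $\Delta(0)$. So by Lemma \ref{lem:T}, each $M_j$ with $j\geq1$ is a highest weight module which is nonintegral for $\alpha_{i_j}$, and $V_y$ has highest weight $y\cdot0$. Its largest quotient which is an $L_k$-module is $L(y\cdot0)$.

Let $\psi_y=\dot\gamma\,\psi_{i_1}\cdots\psi_{i_l}:\bA^l\to G((t))$. By construction, $V_y$ is resolved by the de Rham complex of $\bA^l$ with coefficients in ${}^{\psi_y}(V^k\otimes\C[\bA^l])$. Forms of top degree are placed in homological degree $0$, and the connection is $d+\psi_y^{-1}d\psi_y$.
\end{nolabel}

\begin{nolabel}
Fix $\nu\in\Adm$. From now on a subscript $\nu$ on a $\Sym\h$-module denotes localization at the maximal ideal of $\nu$. On a weight module this is the $\nu$-weight space. For $w\in\tW$ put
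\[ H_j(w,M)=H_j\bigl(\hn_-,{}^{\dot w^{-1}}M\bigr)_\nu . \]
Part a) of the next proposition is a homological form of the exactness of localization at positive level \cite{KT}.
\end{nolabel}

\begin{prop}\label{prop:stalks}
\leavevmode
\begin{enumerate}
\item If $M\in\cO_k$, then $H_j(w,M)=0$ for $j>\ell(w)$.
\item If $\lambda\in\Adm$, then $H_\bullet(w,L(\lambda))$ is finite dimensional, with Euler characteristic $\sgn(w)\langle w[\nu],[\lambda]\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
a) We use induction on $\ell(w)$. Twisting by $Z$ preserves $\cO_k$, so the case of length zero reduces to $w=1$. The weight $\widehat\nu$ is dominant, hence maximal in its block. By the block decomposition \cite{DGK}, the functor $H_0(\hn_-,-)_\nu$ is therefore exact on $\cO_k$. Every object of $\cO_k$ has a resolution by sums of modules with Verma flags, and these are free over $U(\hn_-)$. So the higher homology vanishes.

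Now let $w=s_iv$ with $\ell(w)=\ell(v)+1$, so that $H_j(w,M)\cong H_j(v,{}^{\dot s_i}M)$. The $f_i$-torsion of $M$ is a submodule on which $\varphi_i$ integrates. It is isomorphic to its twist by $\dot s_i$, so the claim holds for it. We may therefore assume that $f_i$ is injective on $M$.

Let $j>\ell(v)$, and consider $\cH_j=H_j(v,M[x])$. It is a module over the Weyl algebra generated by $x$ and $\nabla$. For $x\neq0$ the element $\psi_i(x)$ factors in $\SL_2$ as a lower triangular matrix times an upper triangular one. The second factor acts on $M$. Since $f_i\in\Ad(\dot v)\hn_-$, the first factor normalizes $\Ad(\dot v)\hn_-$ and fixes $\h$ modulo this subalgebra. Hence
\[ \cH_j[x^{-1}]\cong H_j(v,M)\otimes\C[x^{\pm1}]=0 . \]
Thus $x$ acts locally nilpotently on $\cH_j$, which implies that $\cH_j$ is free over $\C[\nabla]$. On the other hand $\cH_j/\nabla\cH_j$ embeds in $H_j(v,T_iM)$, which is zero by induction. So $\cH_j=0$ for all $j>\ell(v)$. The exact sequence
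\[ 0\to M[x]\xrightarrow{\ x\ }M[x]\to{}^{\dot s_i}M\to0 \]
completes the induction.

b) Adjoin the degree derivation to $\hg$. For a smooth weight module $M$, the Casimir operator acts on the weight $\eta$ part of $H_j(\hn_-,M)$ by $|\eta+\widehat\rho|^2-|\widehat\rho|^2$. This is clear for $j=0$. It follows for all $j$ by resolving $M$ by modules induced from the sum of the Cartan subalgebra and some $t^m\g[[t]]$, since these are free over $U(\hn_-)$.

As $\kappa\neq0$, only one weight $\eta$ above $\widehat\nu$ can therefore contribute to $H_\bullet(w,L(\lambda))$. The Chevalley complex is finite dimensional in each weight, because $\Ad(\dot w)\hn_-$ contains only finitely many positive root spaces. Its Euler character is $w^{-1}(\ch L(\lambda))\,\mathsf d$, where $\mathsf d$ is the affine Weyl denominator. Since $e^{\widehat\rho}\mathsf d$ is alternating, the formula follows from \ref{thm:known} a) and \ref{no:F}.
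\end{proof}

\section{Chiral Homology of the Projective Line}\label{sec:line}

In this section we compute the Euler characteristic of three point chiral homology and prove the vanishing theorem. We fix $\lambda,\nu\in\Adm$ throughout.

\begin{nolabel}\label{no:complex}
Take the points $0,1,\infty$ of $\bP^1$, with local coordinates $z$, $z-1$ and $z^{-1}$. Insert $L(\lambda)$ at $0$ and a module $M$ at $1$. At $\infty$ insert the deformed Verma module $\bM_\nu$ for the flag $B_-$. It is induced from $(\Sym\h)_\nu$, on which $a\in\h$ acts by multiplication by $-a$. By Shapiro's lemma, the chiral homology is computed by the Chevalley complex
\[ C(M)=C_\bullet(\n,L(\lambda)\otimes M)_\nu,\qquad \n=\{a\in\g[z^{-1},(z-1)^{-1}]:a(\infty)\in\n_-\}. \]
Here $\h$ acts as the constant functions. For $y\in\cA$ and $\psi\in G$ we define
\[ \Hch_j(\psi)=H_j\bigl(C({}^\psi V_y)\bigr). \]

The largest quotient of $\bM_\nu$ which is an $L_k$-module is $L(\nu)'$. So by Lemma \ref{lem:null}, $\Hch_0(\psi)$ is the space of coinvariants for the weights $\lambda$, $y\cdot0$, $\nu^*$.
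\end{nolabel}

\begin{nolabel}\label{no:families}
Let $\cB_3$ be the stack of bundles on $\bP^1$ with flags at $0,1,\infty$. Let $S$ be a smooth affine variety and $\psi:S\to G((t))$ a map, where $t=z-1$. Regluing the trivial bundle at $1$ by $\psi$ gives maps $S\to\cB_3\to\cB_2$. We write $S^w$ for the locus of type $w$, and we call $S$ \emph{good} if $S\to\cB_3$ is smooth. The complex
\[ C_S(M)=C\bigl({}^\psi(M\otimes\C[S])\bigr) \]
consists of flat $\C[S]$-modules and commutes with base change.

Two families of parabolic bundles $\psi,\psi'$ are isomorphic when $\psi=\eta\psi'b$, where $b$ takes values in $I$, and $\eta$ takes values in $G[t^{-1}]$ with $\eta|_{z=0}\in B_+$ and $\eta|_{z=\infty}\in B_-$. Such an $\eta$ normalizes $\n\otimes\C[S]$, fixes $\h$ modulo this subalgebra, and acts on $L(\lambda)\otimes\C[S]$. So for $M\in\cO_k$, isomorphic families give isomorphic homology modules. For $M=V^k$ we may even take $b$ in $G[[t]]$.

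This has the following consequence. Let $S$ and $S'$ be good, and suppose that the image of $S'$ in $\cB_3$ lies in that of $S$. If $C_S(M)$ has homology only in degree $0$, then so does $C_{S'}(M)$. Indeed $S\times_{\cB_3}S'$ is flat over $S$ and faithfully flat over $S'$.
\end{nolabel}

\begin{nolabel}
The determinant line of the adjoint representation gives a central extension of $G((t))$ by $\C^\times$, with Lie algebra $\hg$. It splits over $G[[t]]$, over $G[t^{-1}]$ and over each $\varphi_i$. A lift $\widehat\psi$ of $\psi$ to this extension makes $C_S(V^k)$ a complex of $\mathcal D_S$-modules, with connection $d+\widehat\psi^{-1}d\widehat\psi$. All our families are products of constants and of maps to $G$ and to the groups $\SL_2$, and we lift them by these splittings. For $\psi_y$ this gives the connection of \ref{no:Vy}. For the standard facts on $\mathcal D$-modules used below, see \cite{HTT}.
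\end{nolabel}

\begin{lem}\label{lem:base}
The complex $C_S(V^k)$ has bounded, regular holonomic homology. Its fiber at a point of $S^w$ has homology $H_\bullet(w,L(\lambda))$. If $S$ is good, its homology is concentrated in degree $0$.
\end{lem}

\begin{proof}
The insertion of $V^k$ can be removed by Shapiro's lemma. This identifies the fibers.

Stratify $S$ by smooth locally closed subvarieties $i_\alpha:S_\alpha\to S$, each contained in some $S^w$. \'Etale locally on $S_\alpha$ the map to $\cB_2$ is constant. So $\psi=\eta\psi_0b$, with $\psi_0$ constant, $b$ in $G[[t]]$ and $\eta$ as in \ref{no:families}. The lifts of the two sides differ by an invertible function.

The actions of $\eta$ and $b$ trivialize the homology of $C_{S_\alpha}(V^k)$. In this trivialization the connection form is the sum of three terms:
\begin{itemize}
\item a multiple of the logarithmic derivative of that invertible function;
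\item a scalar term, which up to sign is $\lambda$ applied to the logarithmic derivative of the $T$-component of $\eta|_{z=0}$, by \ref{no:modules};
\item the action on homology of the form $\eta^{-1}d\eta$, which takes values in $\h\oplus\n$.
\end{itemize}
Now $\n$ acts trivially on its own homology, and the $\h$-component of $\eta^{-1}d\eta$ is the logarithmic derivative of the $T$-component of $\eta|_{z=\infty}$. So the connection has the form $d+\sum A_m\,d\log u_m$, with invertible functions $u_m$ and commuting constant matrices $A_m$. By Proposition \ref{prop:stalks}, the homology of $C_{S_\alpha}(V^k)$ thus consists of regular connections of finite rank, in degrees $0\leq j\leq\ell(w)$.

The complex $C_S(V^k)$ is an iterated extension of the complexes $i_{\alpha*}i_\alpha^!C_S(V^k)$, and
\[ i_\alpha^!C_S(V^k)=C_{S_\alpha}(V^k)[-\operatorname{codim}S_\alpha]. \]
This proves the first assertion. If $S$ is good, we may take the $S^w$ as strata, and they have codimension $\ell(w)$. Then each $i_\alpha^!C_S(V^k)$ lies in nonnegative cohomological degrees. Since $i_{\alpha*}$ is left exact, so does $C_S(V^k)$. But this complex has no terms of positive cohomological degree.
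\end{proof}

\begin{thm}\label{thm:vanishing}
Let $y\in\cA$ have length $l$, and let $\psi\in G$. Let $Y^w_\psi\subset\bA^l$ be the locus of type $w$ for the family $\psi\psi_y$, and put
\[ \zeta_y(\psi)=\sgn(y)\sum_w\sgn(w)\,\chi(Y_\psi^w)\,w\in\Z[\tW]. \]
\begin{enumerate}
\item The homology $\Hch_\bullet(\psi)$ is finite dimensional, with Euler characteristic $\langle\zeta_y(\psi)[\nu],[\lambda]\rangle$.
\item We have $\Hch_j(\psi)=0$ for $j>\dim G/B_+$.
\item If the parabolic bundle defined by $\psi$ is very stable, then $\Hch_j(\psi)=0$ for all $j>0$.
\end{enumerate}
\end{thm}

\begin{proof}
a) By \ref{no:Vy}, the group $\Hch_j(\psi)$ is the de Rham cohomology of $C_{\bA^l}(V^k)$ in degree $l-j$. The de Rham cohomology of a regular holonomic complex is finite dimensional. Its Euler characteristic is the sum, over the strata, of the Euler characteristic of the stratum times that of the fiber. Now apply Lemma \ref{lem:base} and Proposition \ref{prop:stalks} b).

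b) and c). Keep the notation of \ref{no:Vy}. For $0\leq j\leq l$ consider the family
\[ S_j=G\times\SL_2^{\,j},\qquad (\psi,h_1,\dots,h_j)\mapsto\psi\,\dot\gamma\,\varphi_{i_1}(h_1)\cdots\varphi_{i_j}(h_j). \]
These families are good. Indeed the trivial bundle with opposite flags at $0$ and $\infty$ is an open point of $\cB_2$, and $G$ moves the third flag transitively. The element $\dot\gamma$ gives an automorphism of $\cB_3$. Each further factor maps smoothly onto the fibers of a $\bP^1$-fibration of $\cB_3$.

We claim that $C_{S_j}(M_j)$ has homology only in degree $0$. For $j=l$ this is Lemma \ref{lem:base}. Assume it for some $j\geq1$, write $i=i_j$, and let $\cH=H_0(C_{S_j}(M_j))$.

For $a\in\mathfrak{sl}_2$, let $\mathbf a$ be the sum of the left invariant vector field of $a$ on the last factor of $S_j$ and the action of $a$ on $M_j$. These operators commute with the twisted action of $\hg$, so they act on $\cH$. The resulting $\mathfrak{sl}_2$-module is a localization of a quotient of the tensor product of $M_j$ with an integrable module. It is therefore nonintegral, and $\mathbf f$ acts injectively on $\cH$.

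Since $M_{j-1}=T_iM_j$, the complex $C_{S_j}(M_{j-1})$ is quasi-isomorphic to the cone of $\nabla$ on $C_{S_j\times\bA^1}(M_j)$. Here the family is obtained by replacing $h_j$ by $h_j\psi_i(x)$. Take this product as the new coordinate on the last copy of $\SL_2$. The complex then becomes $C_{S_j}(M_j)\otimes\C[x]$, and $\nabla$ becomes $\partial_x+\mathbf f$. This operator is injective on $\cH\otimes\C[x]$, as one sees from the top coefficient.

So $C_{S_j}(M_{j-1})$ has homology only in degree $0$. By \ref{no:families} the same holds for $C_{S_{j-1}}(M_{j-1})$. This proves the claim.

The case $j=0$ says that $C_G(V_y)$ is a flat resolution of its homology in degree $0$. By Lemma \ref{lem:null}, this homology is the sheaf of coinvariants for the weights $\lambda$, $y\cdot0$, $\nu^*$. That sheaf is locally free on the very stable locus, by the proof of Theorem \ref{thm:finite}. So the resolution remains exact on fibers there, which proves c).

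For b), the subvariety $S=\psi\exp(\n_-)\subset G$ is good and has dimension $\dim G/B_+$. Hence $C_S(V_y)$ is a flat resolution of a $\C[S]$-module, and its fibers have no homology in degrees above $\dim S$.
\end{proof}

\section{Fusion Rules}\label{sec:fusion}

In this section we specialize Theorem \ref{thm:vanishing} in two ways. General flags give the structure of $\cF_k$, and coinciding flags give Verlinde's formula. We begin with the ordinary modules.

\begin{lem}\label{lem:ordinary}
For $\mu\in\Adm_0$, multiplication by $[\mu]$ commutes with the action of $\tW$ on $\cF_k$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:null} we may replace $L(\mu)$ by the module induced from $E_\mu$. Regard $E_\mu$ as a $\g[z^{\pm1}]$-module by evaluation at $z=1$. Then Shapiro's lemma gives
\begin{equation}\label{eq:ordinary}
\langle[\mu][\lambda],[\nu]\rangle=\dim H_0\bigl(\hn_-,L(\lambda)\otimes E_\mu\bigr)_\nu .
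\end{equation}
We must show that the left hand side is unchanged when a generator of $\tW$ is applied to both $[\lambda]$ and $[\nu]$. For $\gamma\in Z$ this follows by twisting with $\dot\gamma$, which preserves $\hn_-$ and the isomorphism class of $E_\mu$.

Consider $s_i$. The number \eqref{eq:ordinary} vanishes unless $\nu-\lambda\in P$. So there is nothing to prove if $\alpha_i$ is integral for exactly one of $\lambda$ and $\nu$. If it is integral for both, the two signs cancel.

Suppose it is integral for neither. The operator $1\otimes\psi_i(x)$ gives an isomorphism
\[ T_i\bigl(L(\lambda)\otimes E_\mu\bigr)\cong T_iL(\lambda)\otimes E_\mu=L(s_i\cdot\lambda)\otimes E_\mu . \]
Moreover $T_i$ commutes with taking $\fu_-$-coinvariants. The $\fl$-module $H_0(\fu_-,L(\lambda)\otimes E_\mu)$ is nonintegral, and \eqref{eq:ordinary} is the multiplicity in it of the Verma module of highest weight $\nu$. By Lemma \ref{lem:T}, this equals the multiplicity of the Verma module of highest weight $s_i\cdot\nu$ in $H_0(\fu_-,L(s_i\cdot\lambda)\otimes E_\mu)$.
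\end{proof}

\begin{thm}\label{thm:fusion}
Every $\xi\in\cR$ acts on $\cF_k$ as multiplication by $\xi[0]$. In particular $\xi\mapsto\xi[0]$ is a ring homomorphism $H_\bullet(\Gr,\Z)\cong\cR\to\cF_k$. If $y,y'\in\cA$, $\mu,\mu'\in\Adm_0$ and $N_{\mu\mu'}^{\mu''}=r_0(\mu,\mu',(\mu'')^*)$, then
\[ [y\cdot\mu]\,[y'\cdot\mu']=\sum_{\mu''\in\Adm_0}N_{\mu\mu'}^{\mu''}\ \xi_y\,[y'\cdot\mu'']. \]
\end{thm}

\begin{proof}
Let $y\in\cA$, and let $Y$ be the Bott--Samelson compactification of the cell $\bA^l\cong I\dot yI/I$. For $\psi\in G$, reglue the trivial bundle at $1$ by $\psi$ times a point of $Y$. Keeping the trivialization near $0$ and the flag at $\infty$, we obtain a map $\phi_\psi:Y\to\bX$. The bundles $\phi_\psi^*\cL_\eta$ are trivial, because nothing is modified near $\infty$.

Let $Y'$ be $Y$ or an intersection of its boundary components. Then $Y'$ is again a Bott--Samelson variety, so $G\times Y'\to\cB_2$ is smooth, as in the proof of Theorem \ref{thm:vanishing}. By generic smoothness, $\phi_\psi|_{Y'}$ is transversal to all the $\bX^w$ for general $\psi$. For such $\psi$, Lemma \ref{lem:transversal} gives $\zeta_y(\psi)\in\cR$.

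A general $\psi$ is also very stable. Theorem \ref{thm:vanishing} a) and c) then give
\[ \langle\zeta_y(\psi)[\nu],[\lambda]\rangle=r_0(\lambda,y\cdot0,\nu^*)=\bigl\langle[(y\cdot0)^*][\nu],[\lambda]\bigr\rangle \]
for all $\lambda$ and $\nu$. The set $\cA\cdot0$ is stable under $*$. So for every $y\in\cA$, multiplication by $[y\cdot0]$ is the action of some element of $\cR$.

By Lemma \ref{lem:ordinary} we have $[y\cdot\mu]=y([\mu][0])=[\mu][y\cdot0]$. Thus the ring $\cF_k$ is generated by the classes $[\mu]$ with $\mu\in\Adm_0$ and $[y\cdot0]$ with $y\in\cA$. Any $\xi\in\cR$ commutes with multiplication by the former, by Lemma \ref{lem:ordinary}. It commutes with multiplication by the latter, because $\cR$ is commutative. So $\xi$ is $\cF_k$-linear, that is, it is multiplication by $\xi[0]$.

Since $W$ acts on $[0]$ by the sign character, $\xi_y[0]=y[0]=[y\cdot0]$. Therefore $[y\cdot\mu][y'\cdot\mu']=\xi_y\,y'\bigl([\mu][\mu']\bigr)$. By \eqref{eq:ordinary}, the product $[\mu][\mu']$ involves only weights in $\Adm_0$.
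\end{proof}

\begin{nolabel}
Suppose now that $q$ is prime to $r^\vee$. Identify $e^\mu$ with the function
\[ \exp\bigl(2\pi i(\mu+\rho,x)+\pi i\tau|\mu+\rho|^2/\kappa\bigr) \]
of $\tau$ in the upper half plane and $x\in\h$. Then $[\lambda]$ becomes the numerator of the normalized character of $L(\lambda)$. By \cite{KW89} there is an invertible matrix $S$, with all $S_{0,\sigma}\neq0$, such that
\begin{equation}\label{eq:S}
[\lambda](-1/\tau,x/\tau)=(-i\tau)^{\dim\h/2}e^{\pi i\kappa(x,x)/\tau}\sum_{\sigma\in\Adm}S_{\lambda,\sigma}\,[\sigma](\tau,x).
\end{equation}
It is a scalar multiple of the $S$-matrix of the characters. The scalar cancels in the formula below.
\end{nolabel}

\begin{thm}\label{thm:verlinde}
Let $q$ be prime to $r^\vee$, and let $y\in\cA$ and $\lambda,\nu\in\Adm$. Then
\[ \sum_j(-1)^j\dim\Hch_j(\dot w_0)=\sum_{\sigma\in\Adm}\frac{S_{(y\cdot0)^*,\sigma}\,S_{\nu,\sigma}\,(S^{-1})_{\sigma,\lambda}}{S_{0,\sigma}} . \]
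\end{thm}

\begin{proof}
Write $\zeta=\zeta_y(\dot w_0)$. The torus $T$ acts on the cell $\dot w_0I\dot yI/I$, preserving types, with a single fixed point. The bundle at that point has a reduction to $T$ for which the flags at $0$ and $\infty$ are $B_+$ and $B_-$. So its type is a translation. Hence $\zeta=\pm t_\beta$ for some $\beta\in P^\vee$.

The element $\zeta_y(\psi)[0]$ depends only on the Euler characteristics of the sets $\bigcup_{u\in W}Y_\psi^{wu}$. These sets do not involve the flag at $\infty$. So $\zeta_y(\psi)[0]$ is constant on the open cell $B_+\dot w_0B_+$. By the proof of Theorem \ref{thm:fusion}, it follows that $\zeta[0]=[(y\cdot0)^*]$.

Translations act on our functions by
\[ (t_\beta f)(\tau,x)=e^{2\pi i\kappa(\beta,x)+\pi i\tau\kappa|\beta|^2}f(\tau,x+\tau\beta). \]
Also $[\sigma](\tau,x-\beta)=e^{-2\pi i(\sigma+\rho,\beta)}[\sigma](\tau,x)$. Extend $S$ linearly in its first index. Then \eqref{eq:S} gives
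\[ S_{t_\beta[\nu],\sigma}=e^{-2\pi i(\sigma+\rho,\beta)}S_{\nu,\sigma}. \]
So $S$ diagonalizes $\zeta$. Taking $\nu=0$ shows that the eigenvalues of $\zeta$ are $S_{(y\cdot0)^*,\sigma}/S_{0,\sigma}$. The right hand side in the statement is therefore $\langle\zeta[\nu],[\lambda]\rangle$, and we conclude by Theorem \ref{thm:vanishing} a).
\end{proof}

\section{Examples}\label{sec:examples}

In this section we separate the roles of $p$ and $q$, and compute the vacuum blocks in all genera in three cases.

\begin{cor}\label{cor:product}
Let $q$ be prime to $r^\vee|Z|$. Let $\cF_k^0$ be the span of the $[\mu]$ with $\mu\in\Adm_0$, and let $\cH_q$ be the span of the $[y\cdot0]$ with $y\in\cA\cap\hW$. Then $\cF_k\cong\cF_k^0\otimes\cH_q$ as rings with bases, and $\cH_q$ does not depend on $p$. If $\g$ is simply laced and $g\geq1$, then
\[ r_g(0)=v_g(p-h^\vee)\,\tr_{\cH_q}\bigl(\mathsf h_q^{\,g-1}\bigr),\qquad \mathsf h_q=\sum_{y\in\cA\cap\hW}[y\cdot0][(y\cdot0)^*], \]
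where $v_g(m)$ is the usual Verlinde number of genus $g$ and integrable level $m$.
\end{cor}

\begin{proof}
Here $\Delta(0)$ consists of the real roots $\alpha+nq\delta$, with $\alpha$ a root of $\g$. Let $Z_q\subset W\ltimes qP^\vee$ be the stabilizer in $\tW$ of $\Delta(0)\cap\Delta_+$. It preserves $\Adm_0$, and $\cA Z_q=\cA$. If $y\cdot\mu=y'\cdot\mu'$, then $y^{-1}y'\in Z_q$. Since $q$ is prime to $|Z|$, the group $Z_q$ maps isomorphically onto $\tW/\hW$. So $(\cA\cap\hW)\times\Adm_0\to\Adm$ is a bijection.

The operators $D_\eta$ preserve the cosets of $\hW$, so $\xi_y\in\Z[\hW]$ for $y\in\hW$. As a $\hW$-module, $\cH_q$ is $\Z[\hW]\otimes_{\Z[W(0)]}\sgn$, which depends only on $q$. The first assertion now follows from Theorem \ref{thm:fusion}. The second follows from Corollary \ref{cor:ring} and the identification of the ordinary fusion rules in \cite{Cr}.
\end{proof}

\begin{nolabel}
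We check \eqref{eq:xi0}. The operator $D_\eta$ sends its right hand side to $\langle\eta,K\rangle=0$. Its image in $\Z[\tW]\otimes_{\Z[W]}\sgn$ is that of $s_0$, since $\sum_{i\geq1}a_i^\vee=h^\vee-1$.

Let $\g=\mathfrak{sl}_2$ and let $q\geq3$ be odd. Then $\cH_q$ has a basis $b_0,\dots,b_{q-1}$ indexed by length, and $\xi_{s_0}=1+s_0+s_1$. So
\[ b_1b_j=b_{j-1}+b_j+b_{j+1}\quad(0<j<q-1),\qquad b_1b_{q-1}=b_{q-2}. \]
These are the $\mathfrak{osp}(1|2)$ type rules of \cite{FM}. The characters of this ring are $b_j\mapsto\sin((2j+1)\theta)/\sin\theta$, with $\theta=\pi n/2q$ and $1\leq n\leq q$. Hence
\[ r_g(0)=\sum_{m=1}^{p-1}\Bigl(\frac{p}{2\sin^2(\pi m/p)}\Bigr)^{g-1}\cdot\Bigl(q^{g-1}+\sum_{n=1}^{q-1}\Bigl(\frac{q}{2\sin^2(\pi n/2q)}\Bigr)^{g-1}\Bigr). \]

For $k=-4/3$ this is $6^{g-1}+3^{g-1}+2^{g-1}$. At this level $\Adm=\{0,-2/3,-4/3\}$, and $\zeta_{s_0}(\dot w_0)=-s_0s_1$ sends $[-4/3]$ to $-[0]$. So for $y\cdot0=-2/3$, $\nu=-4/3$ and $\lambda=0$ we get
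\[ \dim\Hch_0(\dot w_0)-\dim\Hch_1(\dot w_0)=-1 . \]
Thus the negative Verlinde coefficient at this level detects a nonzero first chiral homology group.
\end{nolabel}

\begin{nolabel}
Let $\g=\mathfrak{sl}_3$ and $q=2$. Then $\cA\cap\hW=\{1,s_0,s_1s_0,s_2s_0\}$. Call the corresponding basis $1,b,c,c'$. From $\xi_{s_0}=2+s_0+s_1+s_2$ we obtain
\[ b^2=1+c+c'+2b,\qquad bc=bc'=b . \]
Taking $p=3$, we see that $1,c,c'$ are the images of the elements of $Z\subset\cR$, so they form a cyclic group. Thus $\cH_2$ is the representation ring of the alternating group $A_4$. For $k=-3+p/2$ we find
\[ r_g(0)=v_g(p-3)\,\bigl(12^{g-1}+4^{g-1}+2\cdot3^{g-1}\bigr). \]
\end{nolabel}

\begin{nolabel}
Let $\g$ be of type $G_2$, with $\alpha_1$ long, and let $q=2$. Then $\cA=\{1,s_0,s_1s_0,s_2s_1s_0\}$. Call the corresponding basis $1,b_1,b_2,b_3$. From $\xi_{s_0}=3+s_0+2s_1+s_2$ we obtain
\[ b_1^2=1+2b_1+2b_2,\qquad b_1b_2=2b_1+2b_2+b_3,\qquad b_1b_3=b_2 . \]
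Associativity then gives $b_3^2=1$, and the eigenvalues of $b_1$ are $2\pm\sqrt5$ and $\pm1$. So $r_g(0)$ is the corresponding number for the ordinary fusion ring, multiplied by
\[ (20+8\sqrt5)^{g-1}+(20-8\sqrt5)^{g-1}+2\cdot4^{g-1}. \]
\end{nolabel}

\section{Conclusions}\label{sec:conclusion}

On very stable parabolic bundles, the highest weight modules of an admissible affine vertex algebra have finite dimensional conformal blocks which factorize. Their fusion ring is determined by the ordinary fusion rules and the homology of the affine Grassmannian. For the modules $L(y\cdot0)$, the nonnegative fusion rules and the signed Verlinde coefficients are two values of one constructible function, namely the Euler characteristic of chiral homology.

Several questions remain open. We have not computed the ordinary fusion coefficients. For non simply laced $\g$, away from the boundary levels, they must be supplied separately. Our vanishing theorem concerns the universal algebra $V^k$ on the projective line. We expect that the higher chiral homology of $L_k$ itself vanishes at very stable bundles in every genus, but we have not proved this. Finally, the trivial bundle is not very stable in positive genus, so our formulas do not give the untwisted chiral homology of elliptic curves studied in \cite{vEH}. Computing it requires understanding the singularities of the sheaf of coinvariants at that point.

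\end{document}
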